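# Equality of morphic words is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is decidable whether two morphic words are equal. This solves the HD0L ω-equivalence problem. More generally, equality is decidable for multidimensional words that are automatic in two arbitrary abstract numeration systems, and hence for codings of shape-symmetric words. Along the way we prove the Cobham–Semenov theorem for all abstract numeration systems. Both results come from one Padé-type approximation lemma.

## 1. Introduction

### 1.1 Results

A *morphic word* is an infinite word $\varphi(\sigma^\omega(a))$, where $\sigma:A^*\to A^*$ is a morphism with $\sigma(a)\in aA^*$ and $\varphi:A^*\to B^*$ is a morphism. Both morphisms may erase letters.

**Theorem A.** *It is decidable whether two given morphic words are equal.*

An *abstract numeration system* [LR] is a triple $S=(L,\Sigma,<)$, where $L$ is an infinite regular language over an ordered alphabet. The genealogical order $\prec$ (by length, then lexicographically) gives a bijection $\operatorname{rep}:\mathbb N\to L$ with inverse $\operatorname{val}$.

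A map $x$ from $\mathbb N^k$ to a finite set is *$S$-automatic* if a finite automaton outputs $x(i_1,\dots,i_k)$ on reading $\operatorname{rep}(i_1),\dots,\operatorname{rep}(i_k)$ in parallel, padded on the left with a new letter $\#$. A subset of $\mathbb N^k$ is *$S$-recognizable* if its characteristic word is $S$-automatic.

**Theorem B.** *There is an algorithm which, given $k$, two abstract numeration systems $S,S'$, an $S$-automatic word $x$ on $\mathbb N^k$ and an $S'$-automatic word $x'$ on $\mathbb N^k$, decides whether $x=x'$.*

Charlier, Kärki and Rigo [CKR] showed, by an explicit construction, that every coding of a shape-symmetric word is automatic in some abstract numeration system. So Theorem B decides equality of such words in every dimension.

Let $g_S(n)$ be the number of words of length at most $n$ in $L$. As recalled in Lemma 1, there are two possibilities:

- $S$ is *polynomial*: $g_S(n)\sim\kappa n^d$ with $d\ge1$;
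- $S$ is *exponential*: $g_S(n)=\Theta(n^d\lambda^n)$ with $d\ge0$ and $\lambda>1$.

Primes always denote the data of $S'$. We call $S$ and $S'$ *commensurable* if $d=d'$ and one of the following holds for some integers $p,p'\ge1$:

- both systems are exponential and $\lambda^p=\lambda'^{\,p'}$;
- both systems are polynomial and $\kappa p^d=\kappa'p'^{\,d}$.

**Theorem C.** *If $S$ and $S'$ are not commensurable, then every subset of $\mathbb N^k$ that is recognizable in both is definable in Presburger arithmetic.*

We claim no complexity bound for the algorithms. In Section 7 we note that inclusion, unlike equality, is undecidable in the setting of Theorem B.

### 1.2 Previous results

**Equality.** Culik and Harju [CH] decided equality of purely morphic words, the case $\varphi=\mathrm{id}$, in 1984. Durand [D2] decided equality of morphic words generated by primitive substitutions. Honkala and Rigo [HR] related HD0L decision problems to abstract numeration systems and treated slender languages. Ultimate periodicity of morphic words was decided by Durand [D3] and Mitrofanov [M]. The general equality problem is recorded as open by Durand and Leroy [DL, §10.4] and, in 2024, by Zantema [Z].

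**Cobham-type theorems.** For integer bases, Theorem C is due to Cobham [C] when $k=1$ and to Semenov [S] in general. Bès [B] extended it to Pisot numeration systems. For $k=1$, Durand [D1] proved it for substitutions with multiplicatively independent dominant eigenvalues; see [CLR] for the version for abstract numeration systems. Also for $k=1$, Durand and Rigo [DR] treated one polynomial and one exponential system, and left the case of two polynomial systems open.

Theorem C holds in every dimension, with no Pisot or primitivity assumption, and without assuming that addition is recognizable. It also covers two polynomial systems, and exponential systems that differ only in the exponent $d$.

### 1.3 Method

At each level $n$, an automatic word is cut into tiles of finitely many types. Its generating series is then $\sum_c F_cP_{c,n}$ up to a monomial. Here $P_{c,n}$ records the content of a tile of type $c$. The series $F_c$ records the positions of these tiles, and it does not depend on $n$ once the tile lengths are treated as variables.

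A dimension count gives a single multiplier $q$ for which all the products $qF_c$ have a common gap, wider than the tiles. For commensurable systems, this gap reduces equality of the infinite words to a sequence of polynomial identities, which Hilbert's basis theorem can check. For incommensurable systems, the same gap forces a common word to have a rational generating series.

The auxiliary polynomial is in the tradition of Siegel and Mahler. Section 5 is inspired by the way Adamczewski and Faverjon [AF] derive Cobham's theorem from lifting theorems in Mahler's method, although we use no result of that theory. Hilbert's basis theorem is used as in Honkala [H].

### 1.4 Results used without proof

**(T1)** The order on $\mathbb N$ is $S$-recognizable. Every relation that is first-order definable from $<$ and $S$-recognizable relations is effectively $S$-recognizable. In particular, such first-order sentences are decidable [BG].

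**(T2)** For large $n$, a linear recurrence sequence has the form $\sum_\rho\pi_\rho(n)\rho^n$ with nonzero polynomials $\pi_\rho$ and distinct nonzero numbers $\rho$, its *roots*. We use three classical facts; see [BR] for the first two.

- (a) (Berstel.) If the sequence counts the words of length $n$ in an infinite regular language, then the largest modulus $\rho$ of a root is itself a root. Every root of that modulus is $\rho$ times a root of unity.
- (b) (Skolem–Mahler–Lech.) If there is at least one root, and no quotient of two distinct roots is a root of unity, then the sequence has finitely many zeros.
- (c) (Kronecker.) The roots of a polynomially bounded integer linear recurrence sequence are roots of unity.

**(T3)** A set $X\subseteq\mathbb N^k$ is Presburger definable if and only if $\sum_{\mathbf i\in X}t^{\mathbf i}$ is a rational function of $t=(t_1,\dots,t_k)$.

Woods [W, Theorem 1.5] proves this with "rational" meaning that the denominator is a product of factors $1-t^{\mathbf b}$. By [BNZ, Corollary 1.4], a rational series with finitely many distinct coefficients has a denominator that is a product of factors $1-\zeta t^{\mathbf b}$, with $\zeta$ a root of unity. Such a denominator divides one of Woods's form.

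## 2. Tiles and their generating series

Fix $S$ and an $S$-automatic word $x$ on $\mathbb N^k$. We take the letters of $x$ to be integers and put $x(t)=\sum_{\mathbf i}x(\mathbf i)t^{\mathbf i}$. We work in the integral domain
$$\mathcal R=\mathbb Z[[t_1,\dots,t_k]][t_1^{-1},\dots,t_k^{-1}],$$
and write $\mathbf 1=(1,\dots,1)$.

### 2.1 Lengths and weights

Take a complete accessible deterministic automaton for $L$ whose initial state $a$ has no incoming transition. Add a loop labelled $\#$ at $a$, and let $\#$ be the least letter. The matrix $M$ counting the transitions of this automaton has the eigenvalue $1$.

Call a matrix *nondegenerate* if no quotient of two distinct nonzero eigenvalues is a root of unity. Every integer matrix has a computable nondegenerate power, and powers of nondegenerate matrices are nondegenerate. A *step* is an integer $p\ge1$ for which $M^p$ is nondegenerate. Fix a step $p$.

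Let $\ell_n(s)$ be the number of words of length $pn$ accepted from the state $s$. Put
$$g_n=\ell_n(a)=g_S(pn),\qquad \Delta_n=g_{n+1}-g_n .$$
Throughout, $n$ is at least the number of states of each automaton in use. Then $\ell_n(s)$ is a computable exponential polynomial in $n$ whose roots are eigenvalues of $M^p$.

**Lemma 1.**

1. *Each sequence $\ell(s)$ is either zero or asymptotic to a positive multiple of some $n^e\rho^n$ with $\rho\ge1$.*
2. *Either the dominant root $\rho$ of $g$ exceeds $1$, and $\Delta_n\sim(\rho-1)g_n$, or all the $\ell_n(s)$ are polynomials in $n$ with rational coefficients.*
3. *For $s\ne a$, the limit of $\ell_n(s)/\Delta_n$ exists and is a computable nonnegative algebraic number.*
4. *For fixed $m$, we have $g_{n+m}-g_n\ge(m-o(1))\Delta_n$.*

*Proof.* Part 1 follows from (T2a), nondegeneracy and integrality.

Suppose that $s\ne a$ is reached from $a$ by a word over $\Sigma$ of length at most $pm$. Then
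$$\ell_n(s)\le g_{n+m}-g_n=\Delta_n+\dots+\Delta_{n+m-1}.\tag{1}$$
If $g$ has dominant root $1$, all the $\ell(s)$ are therefore polynomially bounded. Their roots are roots of unity by (T2c), and they equal $1$ by nondegeneracy. This proves part 2.

In both cases $\Delta_{n+1}/\Delta_n$ has a finite limit at least $1$. This gives part 4. By (1) it also gives $\ell_n(s)=O(\Delta_n)$ for $s\neq a$, and part 3 follows by comparing leading terms. ∎

Since $g_S$ is nondecreasing and unbounded, this gives the dichotomy of Section 1.1, with computable $d$, $\kappa$ and $\lambda=\rho^{1/p}$.

Let $\Gamma$ be the additive group of sequences generated by the $\ell(s)$ with $s\ne a$. It is finitely generated and torsion-free. Define the *weight* homomorphism
$$w:\Gamma\to\mathbb R,\qquad w(\gamma)=\lim_{n\to\infty}\gamma_n/\Delta_n,$$
and extend it coordinatewise to $w:\Gamma^k\to\mathbb R^k$.

We write elements of the group ring $\mathbb Z[\Gamma^k]$ as $q=\sum q_\gamma z^\gamma$. *Evaluation at level $n$* is the ring homomorphism
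$$q\mapsto q[n]=\sum q_\gamma t^{\gamma_n}\in\mathcal R .$$
By (T2b), distinct elements of $\Gamma$ agree for only finitely many $n$. Hence
$$q\ne0\ \Longrightarrow\ q[n]\ne0\text{ for all large }n.\tag{2}$$

### 2.2 Tiles

For $u\in\Sigma^*$, write $\ell_n(u)$ for $\ell_n(s)$, where $s$ is the state reached from $a$ by $u$. Define intervals of integers
$$I_n(\varepsilon)=[0,g_n),\qquad I_n(u)=\{\operatorname{val}(uv):|v|=pn,\ uv\in L\}\quad(u\ne\varepsilon).$$
As $u$ runs through $\Sigma^*$ in genealogical order, these are consecutive, possibly empty, intervals that partition $\mathbb N$. Explicitly,
$$I_n(u)=[e_n(u)-\ell_n(u),\,e_n(u)),\qquad e_n(u)=g_n+\sum_{\varepsilon\prec v\preceq u}\ell_n(v).$$
The intervals with $|u|\le pm$ partition $[0,g_{n+m})$.

For $\mathbf u=(u_1,\dots,u_k)$, the *tile* of level $n$ is $I_n(\mathbf u)=\prod_jI_n(u_j)$. Its upper corner is $e_n(\mathbf u)=(e_n(u_j))_j$.

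We may assume that the automaton for $x$ has a loop labelled $(\#,\dots,\#)$ at every state. The *type* of $\mathbf u$ consists of the state of that automaton after reading the padded tuple $\mathbf u$, together with the $k$ states reached from $a$ by $u_1,\dots,u_k$. We consider only the types that occur; there are finitely many. A coordinate $j$ is *initial* in a type if its $j$th state is $a$, that is, if $u_j=\varepsilon$.

At a given level, the type of a tile determines its shape and its content. Hence the Laurent polynomial
$$P_{c,n}=\sum_{\mathbf i\in I_n(\mathbf u)}x(\mathbf i)\,t^{\mathbf i-e_n(\mathbf u)}$$
depends only on $n$ and on the type $c$ of $\mathbf u$. Its exponents of $t_j$ lie in $[-\ell_n(u_j),-1]$.

Define formal series with exponents in $\Gamma^k$ by
$$F_c=\sum_{\mathbf u\text{ of type }c}z^{\,e(\mathbf u)-g\mathbf 1}.$$
Let $F_c^{(m)}$ be the finite subsum in which all $|u_j|\le pm$. By Lemma 1(4) we have the following.

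**Tail estimate.** *If $z^\gamma$ is a term of $F_c-F_c^{(m)}$, then all coordinates of $\gamma_n$ are nonnegative and one of them is at least $g_{n+m}-g_n$. All coordinates of $w(\gamma)$ are nonnegative and one of them is at least $m$.*

In particular, for fixed $n$ each monomial in $t$ comes from only finitely many terms of $F_c$. So termwise evaluation $F\mapsto F[n]$ is well defined on the $\mathbb Z[\Gamma^k]$-span of $1$ and the $F_c$, and it preserves linear relations. Summing over all tiles gives
$$x(t)=t^{g_n\mathbf 1}\sum_cF_c[n]\,P_{c,n}.\tag{3}$$

**Lemma 2.** *Let $V_n$ be the finite vector whose entries are all the $t_j^{\pm\ell_n(s)}$ and all the $P_{c,n}$. There is a computable polynomial map $\Phi$ with integer coefficients such that $V_{n+1}=\Phi(V_n)$.*

*Proof.* Each $\ell_{n+1}(s)$ is a fixed sum of lengths of level $n$.

A tile $I_{n+1}(\mathbf u)$ is the disjoint union of its *children*. These are the tiles of level $n$ obtained by reading $p$ more letters in each coordinate and discarding leading $\#$'s. Their types and arrangement depend only on the type $c$ of $\mathbf u$. In each coordinate, the upper corner of a child differs from that of the parent by a fixed sum of lengths of level $n$. So $P_{c,n+1}$ is a fixed sum of polynomials $P_{c',n}$, each multiplied by a monomial in the $t_j^{-\ell_n(s)}$. ∎

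## 3. The gap lemma

Let $G$ be a finitely generated torsion-free abelian group and let $w:G\to\mathbb R^h$ be a homomorphism. Write $\|\gamma\|$ for the largest coordinate of $w(\gamma)$. Call a formal series $\sum f_\gamma z^\gamma$ with integer coefficients *tame* if:

- there is a finitely generated submonoid $\Lambda\subseteq\mathbb R_{\ge0}$ with $\Lambda^h\subseteq w(G)$ such that every term has weight in $\Lambda^h$;
- for each $N$, only finitely many terms have $\|\gamma\|\le N$.

The series $F_c$ are tame, by the tail estimate.

**Lemma 3 (gap lemma).** *Let $H_1,\dots,H_r$ be tame and let $C$ be a positive integer. There are $N\in\mathbb N$ and a nonzero $q\in\mathbb Z[G]$, with all weights in $[0,N]^h$, such that none of the series $qH_i$ has a term with $N<\|\gamma\|\le N+C$.*

*Proof.* Take one monoid $\Lambda$ that works for all the $H_i$. Let $\eta(N)\ge1$ be the cardinality of $(\Lambda\cap[0,N])^h$. Since $\Lambda$ is finitely generated, $\eta$ grows at most polynomially. So there is $N\in C\mathbb N$ with $\eta(N+C)<(1+1/r)\,\eta(N)$, that is,
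$$r\,\bigl(\eta(N+C)-\eta(N)\bigr)<\eta(N).$$

The ring $\mathbb Z[G]$ is graded by weight. For each weight in $w(G)$, the homogeneous component is free of rank one over the domain $R_0=\mathbb Z[\ker w]$. Thus the elements $q$ with weights in $(\Lambda\cap[0,N])^h$ form a free $R_0$-module of rank $\eta(N)$.

Send such a $q$ to the tuple of the parts of $qH_1,\dots,qH_r$ with $N<\|\gamma\|\le N+C$. These parts are finite sums, so this is an $R_0$-linear map to a free module of rank $r(\eta(N+C)-\eta(N))$. That rank is less than $\eta(N)$, so the kernel is nonzero. ∎

## 4. Commensurable systems

Let $S,S'$ be commensurable, let $x$ be $S$-automatic and let $x'$ be $S'$-automatic. Take $p,p'$ as in the definition of commensurability. Multiply them by a common integer so that $M^p\oplus M'^{\,p'}$ is nondegenerate, and use them as steps.

By Lemma 1, the limits
$$\theta=\lim\frac{\Delta'_n}{\Delta_n}\in(0,\infty),\qquad\beta=\lim\frac{g'_n-g_n}{\Delta_n}\in\mathbb R$$
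exist and are computable. In the polynomial case this is because $g_n$ and $g'_n$ have the same leading term. Exchanging the systems if necessary, assume $\beta\ge0$.

Let $\widetilde\Gamma$ be the group of sequences generated by $\Gamma$, $\Gamma'$ and $g'-g$, with weight $w(\gamma)=\lim\gamma_n/\Delta_n$. Put $G=\widetilde\Gamma^k$. Property (2) holds in $\mathbb Z[G]$, by our choice of steps.

Let $D=x(t)-x'(t)$. By (3),
$$D=t^{g_n\mathbf 1}\sum_cH_c[n]\,\Pi_{c,n},$$
where $c$ now runs over the disjoint union of the two sets of types, and
$$(H_c,\Pi_{c,n})=(F_c,\,P_{c,n})\quad\text{or}\quad\bigl(z^{(g'-g)\mathbf 1}F'_c,\,-P'_{c,n}\bigr)$$
respectively. The series $H_c$ are tame.

Fix an integer $K$ larger than $\beta$ and larger than the weights of all $\ell(s)$ and $\ell'(s')$ with $s\ne a$ and $s'\ne a'$. Then:

- (i) all exponents in $\Pi_{c,n}$ are negative;
- (ii) if $j$ is not initial in $c$, the exponents of $t_j$ in $\Pi_{c,n}$ are at least $-K\Delta_n$ for large $n$;
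- (iii) if $j$ is initial in $c$, every term of $H_c$ has $j$th weight $0$ or $\beta$.

Apply the gap lemma to the $H_c$ with $C=3K$, obtaining $N$ and $q$. Let $Q_c\in\mathbb Z[G]$ be the part of $qH_c$ with $\|\gamma\|\le N$. Define Laurent polynomials
$$E_n=\sum_cQ_c[n]\,\Pi_{c,n}.$$

**Proposition 4.** *If $x=x'$, then $E_n=0$ for all large $n$. If $x\ne x'$, then $E_n\ne0$ for all large $n$.*

*Proof.* Put
$$B_n=\{\mathbf i\in\mathbb Z^k:\ \max_ji_j\le g_n+(N+K)\Delta_n\}.$$
We claim that, for large $n$,
$$\text{the part of }q[n]D\text{ with exponents in }B_n\text{ is exactly }t^{g_n\mathbf 1}E_n.\tag{4}$$

Fix $m$ with $\min(m,\theta m)>N+3K$, and let $H_c^{(m)}$ be the corresponding truncation of $H_c$. By the tail estimate and the choice of $q$,
$$qH_c^{(m)}=Q_c+R_c,$$
where $R_c$ is a finite sum of terms with $\|\gamma\|>N+3K$. Therefore
$$q[n]D=t^{g_n\mathbf 1}E_n+t^{g_n\mathbf 1}\sum_cR_c[n]\,\Pi_{c,n}+q[n]\,T_n .$$
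Here $T_n$ is the part of $x(t)$ outside $[0,g_{n+m})^k$ minus the part of $x'(t)$ outside $[0,g'_{n+m})^k$. We examine the three summands.

*First summand.* By (i), all its exponents are at most $g_n+(N+o(1))\Delta_n$. So it is supported in $B_n$.

*Second summand.* Let $z^\gamma$ be a term of $R_c$, and choose $j$ such that its $j$th weight exceeds $N+3K$. If $j$ were initial in $c$, this weight would be at most $N+\beta$ by (iii). So $j$ is not initial. By (ii), all exponents of $t_j$ in $t^{g_n\mathbf 1+\gamma_n}\Pi_{c,n}$ exceed $g_n+(N+2K)\Delta_n$ for large $n$. So this summand is supported outside $B_n$.

*Third summand.* For large $n$, both $g_{n+m}$ and $g'_{n+m}$ exceed $g_n+(N+3K)\Delta_n$. All exponents in $q[n]$ are at least $-o(\Delta_n)$. So this summand is supported outside $B_n$ too.

This proves (4). If $D=0$, it follows that $E_n=0$ for large $n$.

Suppose $D\ne0$, and let $\mathbf i\in\mathbb N^k$ be its lexicographically least exponent. For large $n$ we have $q[n]\ne0$ by (2); let $\mathbf j_n$ be its lexicographically least exponent. Then $t^{\mathbf i+\mathbf j_n}$ occurs in $q[n]D$. Each coordinate of $\mathbf j_n$ is at most $(N+o(1))\Delta_n$, the vector $\mathbf i$ is fixed, and $g_n\to\infty$. Hence $\mathbf i+\mathbf j_n\in B_n$ for large $n$, and $E_n\ne0$ by (4). ∎

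**Lemma 5.** *One can compute $N$, $q$ and the $Q_c$. Given $n_1$, one can decide whether $E_n=0$ for all $n\ge n_1$.*

*Proof.* Elements of $\widetilde\Gamma$ are explicit exponential polynomials. So equality in $G$ is decidable, and weights are computable algebraic numbers. For a given pair $(N,q)$, the conclusion of the gap lemma involves only the truncations $H_c^{(m)}$ with $\min(m,\theta m)>N+C$, so it is decidable. Exhaustive search therefore finds $N$ and $q$, and then the $Q_c$.

Let $V_n$ be the concatenation of the vectors of Lemma 2 for $x$ and $x'$, so that $V_{n+1}=\Phi(V_n)$ for a polynomial map $\Phi$. For fixed $\gamma\in G$, the element $t^{\gamma_n}$ is a fixed monomial in the entries of $V_n$. Thus $E_n=E(V_n)$ for a computable polynomial $E$ with integer coefficients.

By Hilbert's basis theorem, there is $r$ such that $E\circ\Phi^{r+1}$ lies in the ideal generated over $\mathbb Q$ by $E,E\circ\Phi,\dots,E\circ\Phi^r$. Gröbner bases find such an $r$. This ideal is stable under composition with $\Phi$, so it contains every $E\circ\Phi^j$. Hence $E_n=0$ for all $n\ge n_1$ if and only if $E_{n_1}=\dots=E_{n_1+r}=0$. ∎

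## 5. Independent scales force rationality

In this section one word $x$ is both $S$-automatic and $S'$-automatic. Fix any steps for the two systems, and let $(\Gamma,w)$ and $(\Gamma',w')$ be as in Section 2. The *degree* of a monomial in $t$ means its total degree.

**Proposition 6.** *Assume that $k=1$ or that both systems are exponential. Suppose there are sequences $n_i,m_i\to\infty$ and a real number $\theta>0$ such that*
$$\frac{\Delta'_{m_i}}{\Delta_{n_i}}\to\theta,\qquad g'_{m_i}-g_{n_i}=O(\Delta_{n_i}),\qquad w(\Gamma)\cap\theta\,w'(\Gamma')=\{0\}.$$
*Then $x(t)$ is a rational function.*

*Proof.* **Step 1: removing the relations within each system.** Put $f_0=1$. Choose $f_1,\dots,f_r$ among the $F_c$, with $r\ge 0$ maximal, so that $f_0,\dots,f_r$ are linearly independent over $\mathbb Z[\Gamma^k]$. There are $b\ne0$ and $b_{cj}$ in this ring with $bF_c=\sum_jb_{cj}f_j$ for all $c$. By (3),
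$$b[n]\,x(t)=t^{g_n\mathbf 1}\sum_{j=0}^rf_j[n]\,Y_{j,n},\qquad Y_{j,n}=\sum_cb_{cj}[n]\,P_{c,n}.\tag{5}$$

The terms of each Laurent polynomial $Y_{j,n}$ have degree at most $O(\Delta_n)$. For $j\ge1$ they also have degree at least $-O(\Delta_n)$. In the exponential case this holds because all tile lengths, including $g_n$, are $O(\Delta_n)$. If $k=1$, the only tile that may be longer is $I_n(\varepsilon)$. Its type $c$ has $F_c=1$, so $b_{cj}=0$ for $j\ge1$.

Do the same for $S'$, obtaining $b'$, $f'_j$, $Y'_{j,m}$ and an identity (5′).

**Step 2: combining the systems.** Fix a nonprincipal ultrafilter on the indices $i$. Limits in $i$ and the phrase "almost all $i$" refer to it. Let $\mathcal R^*$ be the ultrapower of $\mathcal R$; it is a domain.

Map $\Gamma^k$ and $\Gamma'^{\,k}$ into the ultrapower of $\mathbb Z^k$ by $\gamma\mapsto(\gamma_{n_i})_i$ and $\gamma'\mapsto(\gamma'_{m_i})_i$. Both maps are injective by (T2b). Let $G$ be the group generated by the two images. For $\gamma\in G$ represented by $(\gamma^{(i)})_i$, put
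$$\omega(\gamma)=\lim_i\frac{\deg t^{\gamma^{(i)}}}{\Delta_{n_i}}\in\mathbb R .$$
For the rest of the proof, "weight" means $\omega$. We have $\omega(\Gamma^k)=w(\Gamma)\neq\{0\}$ and $\omega(\Gamma'^{\,k})=\theta w'(\Gamma')$. The map $z^\gamma\mapsto(t^{\gamma^{(i)}})_i$ is an injective ring homomorphism $\mathbb Z[G]\to\mathcal R^*$, which we write $q\mapsto q^*$.

List the series $1,f_1,\dots,f_r,f'_1,\dots,f'_{r'}$ as $H_0,\dots,H_s$. They are tame for $(G,\omega)$. Let $H_j^*\in\mathcal R^*$ be the sequence of evaluations of $H_j$ at the levels $n_i$ or $m_i$, as appropriate.

Call an element of $\mathcal R^*$ *bounded* if, for some $K$ and almost all $i$, its $i$th entry is a Laurent polynomial whose terms have degree in $[-K\Delta_{n_i},K\Delta_{n_i}]$.

Multiply (5) at level $n_i$ by $b'[m_i]$, multiply (5′) at level $m_i$ by $b[n_i]$, subtract, and divide by $t^{g_{n_i}\mathbf 1}$. This gives a relation
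$$\sum_{j=0}^sH_j^*\,\Pi_j=0,\qquad\text{with }\ \Pi_j=\bigl(b'[m_i]\,Y_{j,n_i}\bigr)_i\ \text{ for }1\le j\le r.\tag{6}$$
The elements $\Pi_1,\dots,\Pi_s$ are bounded, by Step 1 and the first two hypotheses. The entries of $\Pi_0$ are Laurent polynomials of degree at most $O(\Delta_{n_i})$. Since the entries of each $H_j^*$ are power series, (6) supplies the lower bound on degrees. So $\Pi_0$ is bounded too. Fix one constant $K$ for all the $\Pi_j$.

**Step 3: $H_0,\dots,H_s$ are linearly independent over $\mathbb Z[G]$.** Suppose that
$$a_0+\sum_{j\ge1}a_jf_j+\sum_{j\ge1}a'_jf'_j=0$$
with coefficients in $\mathbb Z[G]$, and put $U=\sum_{j\ge1}a_jf_j$.

The weights of the terms of $U$ lie in finitely many cosets of $w(\Gamma)$. By the relation, they also lie in finitely many cosets of $\theta w'(\Gamma')$. A coset of the first group meets a coset of the second in at most one point. So $U$ has finitely many weights, and is therefore a finite sum.

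Write $a_j=\sum_\xi z^\xi a_{j\xi}$, where $\xi$ runs over representatives of $G/\Gamma^k$ and $a_{j\xi}\in\mathbb Z[\Gamma^k]$. Different $\xi$ contribute to $U$ with disjoint supports. So each $\sum_{j\ge1}a_{j\xi}f_j$ is a finite sum, and lies in $\mathbb Z[\Gamma^k]$. The independence of $1,f_1,\dots,f_r$ gives $a_{j\xi}=0$. Thus $a_j=0$ for $j\ge1$. In the same way all $a'_j$ vanish, and then $a_0=0$.

Consequently, for $Z=\sum a_jH_j$ with $a_j\in\mathbb Z[G]$, the element $Z^*=\sum a_j^*H_j^*$ is well defined.

For $y=(y_i)\in\mathcal R^*$, put $\nu(y)=\lim_i\operatorname{ord}(y_i)/\Delta_{n_i}$. Here $\operatorname{ord}$ is the least degree of a term, and $\operatorname{ord}0=\infty$. We have:
$$\text{if all terms of }Z\text{ have weight}\ge W,\text{ then }\nu(Z^*)\ge W.\tag{7}$$
To see this, choose $m$ so that $\min(m,\theta m)+\omega(\gamma)\ge W$ for every term $z^\gamma$ of every $a_j$. Split each $H_j$ into its truncation $H_j^{(m)}$ and its tail. By the tail estimate, the tails contribute to $Z$ only terms of weight at least $W$, and they contribute to $Z^*$ an element with $\nu\ge W$. The remaining sum $\sum a_jH_j^{(m)}$ is finite and also has all its weights at least $W$. For a finite sum, (7) is immediate.

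**Step 4: all $\Pi_j$ vanish.** Suppose not. Choose a maximal subfamily $(\Pi_h)_{h\in J}$ that is linearly independent over $\mathbb Z[G]$; it is nonempty. There are $\delta\ne0$ and $\delta_{jh}$ in $\mathbb Z[G]$ with
$$\delta^*\Pi_j=\sum_{h\in J}\delta_{jh}^*\Pi_h\qquad(0\le j\le s),$$
and necessarily $\delta_{hh}=\delta$ for $h\in J$. After multiplying by a monomial of large weight, we may assume that all terms of the $\delta_{jh}$ have nonnegative weight.

The series $Z_h=\sum_j\delta_{jh}H_j$ are then tame, and they are nonzero by Step 3. By (6),
$$\sum_{h\in J}Z_h^*\,\Pi_h=0 .$$

Choose an integer $C>2K+1$ that also exceeds the least weight in each $Z_h$. The gap lemma gives $N$ and $q\ne0$ with $qZ_h=Q_h+R_h$, where $Q_h\in\mathbb Z[G]$ has weights at most $N$ and $R_h$ has weights greater than $N+C$.

Since $\mathbb Z[G]$ is a domain, the least weight in $qZ_h$ is the sum of the least weights in $q$ and in $Z_h$. This sum is at most $N+C$. Hence $Q_h\ne0$.

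Now
$$\sum_{h\in J}Q_h^*\,\Pi_h=-\sum_{h\in J}R_h^*\,\Pi_h .$$
For almost all $i$, the $i$th entry on the left is a Laurent polynomial whose terms have degree at most $(N+K+1)\Delta_{n_i}$. By (7), the right side has $\nu\ge N+C-K>N+K+1$. So both sides are zero. This contradicts the independence of $(\Pi_h)_{h\in J}$.

**Conclusion.** For almost all $i$ we have $b[n_i]\ne0$ and $b'[m_i]\ne0$. By Step 4, for almost all $i$ we then have $Y_{j,n_i}=0$ for $1\le j\le r$. For such a level $n=n_i$, identity (5) reads $b[n]\,x(t)=t^{g_n\mathbf 1}Y_{0,n}$. So $x(t)$ is rational. ∎

**Corollary 7.** *Let $S,S'$ be incommensurable, and let $x$ be automatic in both. Then $x(t)$ is rational in each of the following cases:*

1. *both systems are exponential;*
2. *$k=1$ and both systems are polynomial of the same degree.*

*Proof.* (1) We have $\Delta_n\sim\mu n^d\rho^n$ and $\Delta'_m\sim\mu'm^{d'}\rho'^{\,m}$, with $\mu,\mu'>0$ and $\rho,\rho'>1$. We use a standard density argument (compare [DR, §5.1]). Put
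$$\alpha=\frac{\log\rho}{\log\rho'},\qquad\psi(n)=\alpha n+(d-d')\frac{\log n}{\log\rho'} .$$

Every point of $\mathbb R/\mathbb Z$ is a limit point of $\psi(n)$. Indeed, $\psi(n+1)-\psi(n)\to\alpha$, so the set of limit points is nonempty, closed and stable under adding $\alpha$. This suffices if $\alpha$ is irrational. If $\alpha$ is rational, then $d\ne d'$. Along the multiples of the denominator of $\alpha$, the sequence $\psi$ then agrees modulo $1$ with an unbounded monotone sequence whose increments tend to $0$.

Given $\xi\in\mathbb R$, we can therefore choose integers $n_i,m_i\to\infty$ with $m_i-\psi(n_i)\to\xi$. Then $m_i/n_i\to\alpha$, and
$$\Delta'_{m_i}/\Delta_{n_i}\to(\mu'/\mu)\,\alpha^{d'}\rho'^{\,\xi}.$$
So every $\theta>0$ can be obtained. The second hypothesis of Proposition 6 holds because $g_n=O(\Delta_n)$ and $g'_m=O(\Delta'_m)$. The third excludes only countably many $\theta$.

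(2) Let $m(n)$ be the largest $m$ with $g'_m\le g_n$. Then $g'_{m(n)}\sim g_n$. Since $\Delta_n\sim dg_n/n$ and $\Delta'_m\sim dg'_m/m$, we get
$$\frac{\Delta'_{m(n)}}{\Delta_n}\sim\frac n{m(n)}\to\theta=\frac{p'}p\Bigl(\frac{\kappa'}\kappa\Bigr)^{1/d}.$$
This number is irrational, by incommensurability. The groups $w(\Gamma)$ and $w'(\Gamma')$ lie in $\mathbb Q$ by Lemma 1(2). Finally, $0\le g_n-g'_{m(n)}<\Delta'_{m(n)}=O(\Delta_n)$. So Proposition 6 applies. ∎

## 6. The remaining polynomial cases

**Lemma 8.** *Let $S$ be polynomial of degree $d$. Let $S'$ be exponential, or polynomial of degree $d'>d$. Every word $x$ on $\mathbb N$ that is automatic in both systems is ultimately periodic.*

*Proof.* In dimension one, let $W_n(c)$ be the finite word on a tile of level $n$ and type $c$. Let $\sigma(c)$ list the types of its children in order. Then $W_{n+1}=W_n\circ\sigma$ as morphisms.

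*Claim 1: there is a nonempty word $v$ all of whose powers occur in $x$.*

Use the tiles of $S$. Each $|W_n(c)|$ is a polynomial in $n$. Call $c$ *long* if this polynomial is nonconstant, and *short* otherwise. Every long type has a long child, and all children of a short type are short.

In the parent–child graph on long types, choose a strongly connected component with no edge leaving it. Suppose a type $c$ in it had two long children, counted with multiplicity. Both would lead back to $c$, so $|W_n(c)|\ge|W_{n-h_1}(c)|+|W_{n-h_2}(c)|$ for some fixed $h_1,h_2\ge1$. This would force exponential growth. The component is therefore a cycle, and $\sigma^h(c)=ucu'$ for some $h\ge1$ and some words $u,u'$ of short types.

The restriction of $W_n$ to short types takes finitely many values, and each value determines the next. After replacing $h$ by a multiple, $W_{n+h}$ and $W_n$ agree on short types for large $n$. For such an $n$,
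$$W_{n+jh}(c)=W_n(u)^j\,W_n(c)\,W_n(u')^j\qquad(j\ge0).$$
Since $c$ is long, one of $W_n(u)$ and $W_n(u')$ is nonempty. This proves Claim 1.

By (T1), the set $Y=\{i:x(i)\ne x(i+|v|)\}$ is recognizable in both systems. Suppose that $Y$ is infinite. Call the difference of two consecutive elements of $Y$ a *spacing*. By Claim 1 the spacings are unbounded. Let $\operatorname{sp}(N)$ be the number of distinct spacings in $Y\cap[0,N)$. From now on, tiles are those of the characteristic word of $Y$.

*Claim 2: $\operatorname{sp}(g'_n)=O(n)$.*

Two consecutive elements of $Y$ in a tile of level $n+1$ either lie in one child or are separated by a boundary between children. There are boundedly many types, each with boundedly many children. So each level contributes $O(1)$ new spacings. Since $[0,g'_n)$ is a tile of level $n$ for $S'$, the claim follows.

*Claim 3: $\operatorname{sp}(g_n)\ge\epsilon n$ for some $\epsilon>0$ and all large $n$.*

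Use the tiles of $S$. The set of types $c$ for which $W_n(c)$ contains a $1$ determines the corresponding set for $n+1$. After multiplying the step by a constant, which does not affect the claim, this set is constant for $n\ge n_1$. Call its members *occupied*.

For occupied $c$, let $A_n(c)$ and $Z_n(c)$ be the numbers of leading and trailing zeros of $W_n(c)$. Then $A_{n+1}(c)$ is the value of $A_n$ on the first occupied child, plus the lengths of the children before it. The same holds symmetrically for $Z_{n+1}(c)$. So these are polynomially bounded integer linear recurrence sequences. By (T2c), they are eventually polynomial on each residue class modulo some integer.

Let $c_1,c_2$ be successive occupied children of a type $c$. They produce in $W_{n+1}(c)$ the spacing
$$f(n)=Z_n(c_1)+(\text{total length of the children between them})+A_n(c_2)+1 .$$
There are finitely many such functions $f$. Consider two consecutive elements of $Y$ and the least level $\ge n_1$ at which they share a tile. If this level is $n_1$, their spacing is one of finitely many numbers. Otherwise it is a value of one of the functions $f$.

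Hence some $f$ is unbounded, and so it is eventually a nonconstant polynomial on some residue class. It therefore takes $\Omega(n)$ distinct values on $[n_1,n]$. Fix a word $u$ of the corresponding type $c$. All these values are spacings inside $[0,g_{n+1+|u|})$. This proves Claim 3.

Claim 3 gives $\operatorname{sp}(N)=\Omega(N^{1/d})$. Claim 2 gives $\operatorname{sp}(N)=O(\log N)$ or $O(N^{1/d'})$. This is a contradiction. So $Y$ is finite and $x$ is ultimately periodic. ∎

The next lemma passes from dimension one to all dimensions.

**Lemma 9.** *Let $S$ be polynomial and let $X\subseteq\mathbb N^k$ be $S$-recognizable. Suppose that every subset of $\mathbb N$ definable in $(\mathbb N,<,X)$ is ultimately periodic. Then $X$ is Presburger definable.*

*Proof.* We first show that every definable function $f:\mathbb N\to\mathbb N$ satisfies
$$f(i)\le i+O(1).\tag{8}$$
Replacing $f(i)$ by $\max(i,f(0),\dots,f(i))$, we may assume that $f$ is nondecreasing and $f(i)\ge i$. Its graph is recognizable by (T1), so the pumping lemma gives $|\operatorname{rep}f(i)|\le|\operatorname{rep}i|+O(1)$. Since $g_S(n)\sim\kappa n^d$, it follows that $f(i)/i\to1$.

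Let $a_0<a_1<\cdots$ be the points where $f$ takes a new value. The sets $\{a_j\}$ and $\{f(a_j)\}$ are infinite and definable, hence ultimately periodic. So $a_j=\alpha j+O(1)$ and $f(a_j)=\alpha'j+O(1)$ for some $\alpha,\alpha'>0$. Since $f(i)/i\to1$, we have $\alpha=\alpha'$. As $f$ is constant on each $[a_j,a_{j+1})$, this proves (8).

Now let $J\subseteq\{1,\dots,k\}$, with complement $\bar J$. Call two tuples $\mathbf v,\mathbf v'\in[n,\infty)^J$ *$n$-equivalent* if
$$(\mathbf u,\mathbf v)\in X\iff(\mathbf u,\mathbf v')\in X\qquad\text{for all }\mathbf u\in[0,n)^{\bar J}.$$
There are finitely many classes. The least $b\ge n$ such that every class meets $[n,b]^J$ is a definable function of $n$. By (8), there is a constant $B$ such that every class contains a tuple $n\mathbf 1+\mathbf r$ with $\mathbf r\in[0,B]^J$. Give the class the *name* $(J,\mathbf r)$, with $\mathbf r$ lexicographically least. The possible names form a finite set independent of $n$.

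For $\mathbf i\in\mathbb N^k$, put $J_n=\{j:i_j\ge n\}$, and let $s_n$ be the name of the $n$-class of $\mathbf i|_{J_n}$. For $n>\max_ji_j$ this is the empty name. The name $s_0$ determines whether $\mathbf i\in X$.

Two $(n+1)$-equivalent tuples become $n$-equivalent when both are extended by the value $n$ on the same set of new coordinates. Therefore
$$s_n=\tau_n(s_{n+1},\,J_n\setminus J_{n+1}).$$
Here, for $E$ disjoint from $J$, we define $\tau_n((J,\mathbf r),E)$ as the name of the $n$-class of the tuple that equals $(n+1)\mathbf 1+\mathbf r$ on $J$ and $n$ on $E$.

There are finitely many possible tables $\tau_n$, and the set of $n$ with a given table is definable. So the sequence $(\tau_n)$ is ultimately periodic.

Encode $\mathbf i$ by the word $J_1J_2\cdots J_m$, where $m=\max_ji_j$. A finite automaton reading this word can store the last letter, the position within the ultimately periodic sequence $(\tau_n)$, and the composite of the maps $\tau_n(\cdot,J_n\setminus J_{n+1})$ met so far. At the end it knows $s_0$. So the encodings of the elements of $X$ form a regular language.

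Finally, $\mathbf i$ is the sum of the indicator vectors of $J_1,\dots,J_m$. By Parikh's theorem $X$ is semilinear, hence Presburger definable. ∎

## 7. Proofs of the theorems

**Proof of Theorem C.** If both systems are exponential, apply Corollary 7(1) and (T3).

Otherwise one of them, say $S$, is polynomial. Every subset of $\mathbb N$ recognizable in both systems is then ultimately periodic. This follows from Corollary 7(2) and (T3) if both are polynomial of the same degree. In the other cases it follows from Lemma 8, with the systems exchanged if necessary.

Let $X\subseteq\mathbb N^k$ be recognizable in both systems. By (T1), so is every subset of $\mathbb N$ definable in $(\mathbb N,<,X)$. Lemma 9 now applies. ∎

**Proof of Theorem B.** Run three searches in parallel.

1. Search for $\mathbf i$ with $x(\mathbf i)\ne x'(\mathbf i)$. If one is found, answer *no*.
2. Search for $A,B\in\mathbb Z[t]$ with $B\ne0$ and $Bx(t)=A=Bx'(t)$. If they are found, answer *yes*.
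3. Search for $p,p'$ witnessing commensurability. If they are found, construct the sequence $E_n$ of Section 4, and search for $n_1$ such that $E_n=0$ for all $n\ge n_1$. If one is found, answer *yes*.

Each test in search 2 is decidable by (T1). Indeed, for fixed $A$ and $B$, the identity $Bx(t)=A$ prescribes at every point the value of a fixed linear combination of fixed translates of $x$. Since $x$ takes finitely many values, this is a first-order sentence in $<$ and the level sets of $x$. The same holds for $x'$. Each test in search 3 is decidable by Lemma 5.

The answers are correct. For search 2 this is because $\mathcal R$ is a domain, and for search 3 it is Proposition 4.

It remains to show that some search stops. If $x\ne x'$, search 1 stops. If $x=x'$ and the systems are commensurable, search 3 stops by Proposition 4. If $x=x'$ and they are not commensurable, every level set of $x$ is Presburger definable by Theorem C. Then $x(t)$ is rational by (T3), and search 2 stops. ∎

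**Proof of Theorem A.** It suffices to present $\varphi(\sigma^\omega(a))$ effectively as an automatic word. This is known [RM]. We recall a construction that allows erasing morphisms.

Take the letters of $A$ as states. For $0\le j<|\sigma(c)|$, put a transition labelled $j$ from $c$ to the letter in position $j$ of $\sigma(c)$. The paths of length $n$ from $a$, in lexicographic order, end at the successive letters of $\sigma^n(a)$. The label $0$ loops at $a$. So the paths $u$ from $a$ that do not begin with $0$, in genealogical order, end at the successive letters $c(u)$ of $\sigma^\omega(a)$.

Add new letters $\bar0<\bar1<\cdots$. Let $L$ consist of the words $u\bar\jmath$, where $u$ is such a path and $0\le j<|\varphi(c(u))|$. This language is regular, and its words in genealogical order correspond to the successive positions of $\varphi(\sigma^\omega(a))$. On input $u\bar\jmath$, an automaton outputs the letter in position $j$ of $\varphi(c(u))$. Now apply Theorem B with $k=1$. ∎

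**Remark (inclusion is undecidable).** Let $S$ be the binary system and let $S'$ be built on $a^*b^*\cup a^*c^*$ with $a<b<c$. Then $\operatorname{val}_{S'}(a^n)=n^2$, so $R=\{(n^2,(n+1)^2):n\in\mathbb N\}$ is $S'$-recognizable. The condition $y=n^2$ holds if and only if some $y'$ satisfies $(y,y')\in R$ and $y'=y+2n+1$.

With extra variables, every Diophantine equation thus becomes a system of linear equations together with constraints of the form $(y,y')\in R$. The linear equations define an $S$-recognizable set $X$, and the constraints define an $S'$-recognizable set $X'$. The equation has no solution exactly when $X\subseteq\mathbb N^k\setminus X'$. By the unsolvability of Hilbert's tenth problem, this inclusion is undecidable when $k$ is part of the input. So equality cannot be replaced by inclusion in Theorem B, even for these two fixed systems.
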